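\documentclass[reqno]{amsart}
\usepackage[margin=3cm,a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{Introthm}{Theorem}
\renewcommand{\theIntrothm}{\Alph{Introthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\D}{\mathcal{D}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
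\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\Id}{\mathrm{Id}}

\title[Auto-equivalences of degenerate abelian varieties]{\MakeUppercase{Auto-equivalences, transitivity and Fourier--Mukai partners of degenerate abelian varieties via Delaunay decompositions}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the group of derived auto-equivalences of every stable limit of principally polarized abelian varieties, in any dimension and of any torus rank, and we decide when two such limits are derived equivalent. This extends the theorems of Orlov and Polishchuk on abelian varieties to the whole main component of Alexeev's moduli space. It also extends the theorem of Burban and Kreussler on the nodal cubic to all dimensions. We deduce that points and line bundles lie in a common orbit if and only if the Delaunay decomposition of the limit consists of cubes. At the other extreme, a totally degenerate limit without nodal factor has only standard auto-equivalences. The results apply to the canonical compactified Jacobians of all stable curves.
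\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\noindent This paper is about the derived categories of the singular varieties which lie over the boundary of the moduli space of principally polarized abelian varieties. By work of Alexeev and Nakamura \cite{AN}, a one-parameter family of principally polarized abelian varieties has a canonical limit after a finite base change. We call these varieties \textit{stable limits}. They underlie the points of the main component of Alexeev's moduli space \cite{Ale02}, and they include the canonical compactified Jacobians of all stable curves \cite{Ale04}. The only singular example in dimension one is the nodal cubic $C_1$. A typical example in dimension two consists of two projective planes glued along their coordinate triangles.\medskip

\noindent For an abelian variety $B$, Mukai \cite{Muk} found an equivalence $\D^b(B)\simeq\D^b(\hat B)$ which turns points into line bundles. Orlov \cite{Orl} and Polishchuk \cite{Pol96} described all equivalences between abelian varieties in terms of isometric isomorphisms $\hat B\times B\to\hat B'\times B'$. In particular, $\Aut(\D^b(B))$ is an extension of the group $U(B)$ of isometric automorphisms by $\Z\times\hat B\times B$.

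For singular curves of genus one, Polishchuk \cite{Pol02} asked whether all spherical objects form a single orbit. Burban and Kreussler \cite{BK} proved this for $C_1$ and computed $\Aut(\D^b(C_1))$. Opper \cite{Opp} did the same for every cycle $C_n$ of projective lines, using curves on a punctured torus. In higher dimension, Arinkin \cite{Ari} and Melo--Rapagnetta--Viviani \cite{MRV} extended Mukai's transform to fine compactified Jacobians, and Kass \cite{Kas} proved autoduality of the group $\Pic^0$ for stable limits. These works do not determine the set of all equivalences.\medskip

\noindent A classification of indecomposable objects as in \cite{Opp} is not available in higher dimension. We use instead the algebraic torus which acts on the derived category. Every equivalence lifts to the category of equivariant objects. For $C_1$, this step corresponds to passing from the punctured torus to its universal abelian cover. The lift is then constrained by the weights of $\Ext$-groups, by the extreme vertices of supports and by commutators of functors.\medskip

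\noindent Throughout, $\Bbbk$ is an algebraically closed field of characteristic zero. A stable limit $X=X(\Delta,G,u)$ is built from a Delaunay decomposition $\Delta$ of a lattice $M$, an extension $G$ of an abelian variety $B$ by the torus with character group $M$, and a homomorphism $u\colon M\to G$. We call any projective scheme obtained from such data a \textit{Delaunay variety} (Definition \ref{DefVariety}). The decomposition splits canonically as the product of a decomposition $\Delta_0$ and of $r$ copies of the decomposition of $\R$ into unit intervals, with $r$ maximal. We refer to the latter as \textit{nodal factors} and call $\Delta$ \textit{cubical} if there is no other factor. Set
\[
\Gamma(\Delta)=\big(\mathrm{E}(\Delta_0)\rtimes\Aut(\Delta_0)\big)\times\big(\SL_2(\Z)\wr\mathfrak S_r\big).
\]
Here $\Aut(\Delta_0)$ is the finite group of linear symmetries of $\Delta_0$, and $\mathrm E(\Delta_0)$ is the additive group of lattice endomorphisms for which every edge of $\Delta_0$ is an eigenvector. The group $\Gamma(\Delta)$ acts on $H=M\oplus M$. The pair $(G,u)$ gives a homomorphism $c\colon H\to\hat B\times B$ together with a commutator pairing $q$, and we call $(c,q)$ the \textit{period} of $X$.\medskip

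\noindent Our first result computes the group of auto-equivalences.

\begin{Introthm}[Theorem \ref{ThmAut}]\label{A}
For every Delaunay variety $X$, and in particular for every stable limit, there is a short exact sequence
\[
\mathbf 1\longrightarrow\Z\times G^+\times\Pic^0(X)\longrightarrow\Aut(\D^b(X))\longrightarrow U(X)\longrightarrow\mathbf 1,
\]
where $U(X)\subseteq\Gamma(\Delta)\times U(B)$ consists of the pairs which respect the period (Definition \ref{DefRespect}). The commutative group $G^+\subseteq\Aut(X)$ contains $G$ with finite index and equals $G$ if $\rk M\le4$.
\end{Introthm}

\noindent For $M=0$ this is Orlov's theorem, and for $X=C_1$ it gives $U(X)=\SL_2(\Z)$. The set $\Gamma(\Delta,\Delta')$ in the next theorem is the analogue of $\Gamma(\Delta)$ for two decompositions (Definition \ref{DefGamma}).

\begin{Introthm}[Theorem \ref{ThmTorelli}]\label{B}
Two Delaunay varieties $X$ and $X'$ are derived equivalent if and only if there exist $f\in\Gamma(\Delta,\Delta')$ and an isometric isomorphism $\gamma\colon\hat B\times B\to\hat B'\times B'$ such that $(f,\gamma)$ respects the periods. In particular, $\D^b(X)$ determines $\Delta$ and $\D^b(B)$.
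\end{Introthm}

\noindent The first instance of Polishchuk's question is whether points and line bundles lie in a common orbit. This makes sense in every dimension, and the answer is usually negative.

\begin{Introthm}[Theorem \ref{ThmTransitivity}]\label{C}
Let $X$ be a stable limit. Some auto-equivalence of $\D^b(X)$ maps the skyscraper sheaf of a smooth point to a line bundle if and only if $\Delta$ is cubical.
\end{Introthm}

\noindent For the canonical compactified Jacobian of a stable curve, the condition says that no two circuits of the dual graph share an edge (Example \ref{ExJacobian}). So the results of \cite{Ari,MRV} do not extend from fine compactified Jacobians to canonical ones. In fact, most stable limits satisfy the conclusion of the Bondal--Orlov theorem \cite{BO} within their class, although their dualizing sheaves are trivial.

\begin{Introthm}[Theorem \ref{ThmRigid}]\label{DD}
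Suppose that $\Delta$ has no nodal factor and that the line bundles which define the extension $G$ are Zariski dense in $\hat B$, for instance because $B=0$. Then every derived equivalence from $X$ to a Delaunay variety is a composition of a shift, an isomorphism and the tensor product with a line bundle.
\end{Introthm}

\noindent We treat only limits of \textit{principal} polarizations. The cycles $C_n$ with $n\ge2$ are therefore not covered, and our results do not contain those of \cite{Opp} for these curves. Remark \ref{RemLimits} explains where the assumption enters.

The proofs use Orlov's theorem for the abelian part and the spherical twists of $C_1$. They also adapt Rouquier's theorem on $\Aut^0\ltimes\Pic^0$ \cite{Rou} and the recognition of point objects from \cite{BO}. Lifting equivalences to equivariant categories is a familiar method for finite groups \cite{Plo}. Zuo \cite{Zuo} recently combined it with a product decomposition of equivalences in order to treat moduli spaces of vector bundles.

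\subsection*{Organization of the paper}
Section \ref{SecVarieties} introduces Delaunay varieties and characterizes their nodal factors. In Section \ref{SecEquivariant} we define the equivariant category and the period, and we lift equivalences. Section \ref{SecElementary} constructs a list of equivalences between equivariant categories. Section \ref{SecClassification} is the core of the paper and shows that the list is complete. Theorems \ref{A} and \ref{B} are deduced in Section \ref{SecProofs}, and Theorems \ref{C} and \ref{DD} in Section \ref{SecTransitivity}. The appendix proves the version of Rouquier's theorem which we need.

\section*{Conventions and general notation}

\noindent We write $\D(\mathcal X)$ for the dg category of quasi-coherent complexes on a scheme or stack $\mathcal X$, and $\D^b(\mathcal X)$ for its bounded coherent part. All functors are derived and $\Bbbk$-linear, and $\Aut(-)$ of a category is the group of isomorphism classes of auto-equivalences. We put $\Hom^\bullet(E,F)=\bigoplus_i\Hom(E,F[i])$. Objects attached to a second variety $X'$ carry a prime.

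For connected reduced projective schemes, every triangle equivalence $\D^b(X)\to\D^b(X')$ has a unique Fourier--Mukai kernel \cite{Bal,LO,CS}, which is relatively perfect over both factors \cite{Bal}. We identify such equivalences with equivalences $\D(X)\to\D(X')$. An equivalence is \textbf{standard} if it is a composition of a shift, an isomorphism and a tensor product with a line bundle.

A point $(\xi,b)\in\hat B\times B$ acts on $\D(B)$ by $\cP_\xi\otimes t_{b*}(-)$, where $\cP$ is the Poincar\'e bundle and $t_b$ is the translation. An isomorphism $\gamma=\left(\begin{smallmatrix}x&y\\z&w\end{smallmatrix}\right)\colon\hat B\times B\to\hat B'\times B'$ is \textbf{isometric} if $\gamma^{-1}=\left(\begin{smallmatrix}\hat w&-\hat y\\-\hat z&\hat x\end{smallmatrix}\right)$. By \textbf{Orlov's theorem} we mean the following statements from \cite{Orl}. Every equivalence $\Psi_B\colon\D(B)\to\D(B')$ conjugates $\hat B\times B$ onto $\hat B'\times B'$ by an isometric isomorphism. Every isometric isomorphism arises in this way, and it determines $\Psi_B$ up to shifts and elements of $\hat B\times B$.

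\section{Degenerate abelian varieties and their Delaunay decompositions}\label{SecVarieties}

\noindent We recall the construction of stable limits from \cite{AN} and prove the one combinatorial fact about them which is needed later.

\subsection{Delaunay decompositions and nodal factors}
Let $M$ be a lattice with a positive definite rational form $\langle-,-\rangle$. A sphere in $M_\R$ is \textit{empty} if its interior contains no lattice point. The convex hull of all lattice points on an empty sphere is a \textbf{cell}. The cells form the \textbf{Delaunay decomposition} $\Delta$ of $M_\R$. Its vertex set is $M$, and it is invariant under $-1$ and under translations by $M$.

A vector $a\in M$ is an \textbf{edge vector} if $[0,a]$ is a one-dimensional cell. Edge vectors are primitive and generate $M$. Two edge vectors $a,b$ are \textbf{cellmates} if $0,a,b$ lie in a common cell.

\begin{lem}\label{LemAcute}
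If $0,a,b$ are vertices of a cell, then $\langle a,b\rangle\ge0$. Every two-dimensional cell is an acute triangle or a rectangle.
\end{lem}
\begin{proof}
Let $z$ be the center of a sphere which defines the cell. Since $a+b$ does not lie inside the sphere, $|a+b|^2\ge2\langle a+b,z\rangle=|a|^2+|b|^2$. Equality means that $a+b$ is a vertex of the cell. So a two-dimensional cell has no obtuse angle, and it is a rectangle as soon as it has a right angle.
\end{proof}

\begin{definition}
An edge vector $e$ is \textbf{nodal} if it is orthogonal to all edge vectors other than $\pm e$. We denote the nodal vectors by $\pm e_1,\dots,\pm e_r$, put $M_i=\Z e_i$, and let $M_0$ be the sublattice generated by the remaining edge vectors. We call $\Delta$ \textbf{cubical} if $M_0=0$.
\end{definition}

\noindent The sum $M=M_0\oplus\dots\oplus M_r$ is orthogonal, and hence $\Delta=\Delta_0\times\dots\times\Delta_r$. The next lemma shows that this splitting depends only on $\Delta$.

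\begin{lem}\label{LemNodal}
The space $(M_0)_\R$ is spanned by the sums $a+b$, where $a$ and $b$ are edge vectors which are not cellmates.
\end{lem}
\begin{proof}
A nodal vector is a cellmate of every edge vector except its negative. Hence all these sums lie in $M_0$. Conversely, let $\ell$ be a linear form which vanishes on them and let $b$ be an edge vector with $\ell(b)\ne0$. We have to show that $b$ is nodal.

Suppose that $0,b,c$ are the vertices of a triangular cell. By Lemma \ref{LemAcute}, $b$ has negative inner product with $-c$ and with $c-b$, so it is a cellmate of neither. This gives $\ell(b)=\ell(c)$ and $\ell(c)=0$, a contradiction. Thus all two-dimensional cells containing $[0,b]$ are rectangles.

Now let $c\ne\pm b$ be an edge vector. The numbers $\ell(b+c)$ and $\ell(b-c)$ are not both zero. After changing the sign of $c$ we may therefore assume that $[0,b]$ and $[0,c]$ are edges of a cell $\sigma$. Let $c_1,\dots,c_k$ be the other edge vectors at $0$ of the two-dimensional faces of $\sigma$ which contain $[0,b]$. They are orthogonal to $b$ and generate the cone $\R_{\ge0}\sigma$ modulo $\R b$. So $c=tb+\sum t_jc_j$ with $t_j\ge0$, and $t\ge0$ by Lemma \ref{LemAcute}. As $c$ spans an extremal ray different from that of $b$, we get $t=0$. Hence $\langle b,c\rangle=0$.
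\end{proof}

\subsection{Delaunay varieties}
Let $T=\Spec\Bbbk[M]$. Every cell $\sigma$ defines a normal projective toric variety $Z_\sigma$ with open $T$-orbit $O_\sigma$. Gluing these along faces produces a connected reduced $T$-scheme $Z=Z_\Delta$, locally of finite type. It has one fixed point $p_v$ for each $v\in M$. The affine open sets $U_v=\bigcup_{\sigma\ni v}O_\sigma$ cover $Z$. Each of them is the spectrum of the ring
\[
R=\bigoplus_{m\in M}\Bbbk x^m,\qquad x^mx^{m'}=\begin{cases}x^{m+m'},&\text{if }m,m'\in\R_{\ge0}\sigma\text{ for some cell }\sigma\ni0;\\0,&\text{otherwise.}\end{cases}
\]
Let $Y$ be a second copy of $M$. For $y\in Y$, the identity of $R$ defines isomorphisms $U_v\to U_{v+y}$. They glue to a $T$-equivariant automorphism $s_y$ of $Z$.

\begin{definition}\label{DefVariety}
Let $G$ be an extension of an abelian variety $B$ by $T$ and let $u\colon Y\to G(\Bbbk)$ be a homomorphism. The group $Y$ acts freely on $\tilde X=G\times^TZ$ by the automorphisms $u(y)s_y$. If the quotient $X=X(\Delta,G,u)=\tilde X/Y$ is a projective scheme, we call it a \textbf{Delaunay variety}.
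\end{definition}

\noindent The extension $G$ amounts to a homomorphism $M\to\hat B$. The map $u$ amounts to a homomorphism $Y\to B$ together with a bimultiplicative trivialization $\tau$ of the pullback of $\cP^{-1}$ to $M\times Y$. By \cite{AN}, every stable limit is a Delaunay variety whose data are \textbf{symmetric}. This means that a principal polarization of $B$ identifies the two homomorphisms (up to a sign which depends on conventions) and that $\tau$ is symmetric. For every $\Delta$, the variety $X(\Delta,T,1)$ is a stable limit. For $M=\Z$ it is the nodal cubic $C_1$, and $Z$ is an infinite chain of projective lines.

\section{The equivariant category and the period}\label{SecEquivariant}

\noindent In this section we replace $\D(X)$ by a category which depends only on $B$ and $\Delta$. The remaining data of $X$ become an action of a lattice on this category.

\subsection{The equivariant category}
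Let $\cZ=[Z/T]$, so that $[\tilde X/T]=B\times\cZ$ and $\cZ=\cZ_0\times\dots\times\cZ_r$. We put
\[
\C=\D(B\times\cZ),\qquad H=M\oplus Y,\qquad N^0=\hat B\times B,\qquad N=N^0\times H.
\]
The splitting of $M$ induces a splitting $H=H_0\oplus\dots\oplus H_r$ with $H_i=M_i\oplus Y_i$. Let $\chi^m$ be the line bundle on $\cZ$ given by $m\in M$. The functors $\chi^m\otimes s_{y*}(-)$ define an action of $H$ on $\D(\cZ)$, which we call the \textbf{canonical action}. Together with the action of $N^0$ on $\D(B)$, it embeds $N$ into $\Aut(\C)$.

Let $\C^b\subseteq\C$ consist of the bounded coherent complexes with quasi-compact support. For $E\in\C^b$, the image in $Z$ of the support of $E$ is a finite union of varieties $Z_\sigma$. We denote the set of vertices of these cells by $V(E)$. It is empty only if $E=0$.

\begin{lem}\label{LemGenerators}
Let $Z'\subseteq Z$ be closed and $T$-invariant. Every object of $\C^b$ which is supported over $Z'$ lies in the thick subcategory generated by the sheaves $W\boxtimes(\chi^m\otimes\cO_{Z_\sigma})$, where $W$ is coherent on $B$ and $Z_\sigma\subseteq Z'$.
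\end{lem}
\begin{proof}
It suffices to treat a sheaf $F$. We use induction on the number of orbits in the image of its support. Let $O_\sigma$ be open in this image. After filtering by powers of the ideal of $Z_\sigma$, we may assume that $F$ is a sheaf on $B\times Z_\sigma$. Over $O_\sigma$ it decomposes under the stabilizer, so it agrees there with a finite sum $F'$ of the listed sheaves. This isomorphism extends to a map $F''\to F$, where $F''\subseteq F'$ is an equivariant subsheaf equal to $F'$ over $O_\sigma$. The induction hypothesis applies to $F'/F''$ and to the kernel and cokernel of the map.
\end{proof}

\noindent The variety $X$ defines its own action of $H$ on $\C=\D([\tilde X/T])$. Here $M$ acts by characters of $T$ and $Y$ by deck transformations. We call it the \textbf{action of $X$}. The dual torus $\bT=\Hom(H,\bG_m)=T\times\hat T$, where $\hat T=\Hom(Y,\bG_m)$, acts on $\D(X)$ by automorphisms and by flat line bundles. By descent, $\D(X)$ is the category of coinvariants of $H$ in $\C$. The stack $B\bT$ is $1$-affine \cite{Gai}. This means that invariants and coinvariants are mutually inverse operations between cocomplete dg categories with a $\bT$-action and those with an $H$-action. Thus
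\begin{equation}\label{EqDuality}
\D(X)\simeq\C_H,\qquad\C\simeq\D(X)^{\bT}.
\end{equation}
Let $\pi_!\colon\C\to\D(X)$ be the canonical functor. The pullback of $\pi_!E$ to $\tilde X$ is the direct sum of all $Y$-translates of $E$. Hence $\pi_!$ is t-exact and conservative, and $E\in\C^b$ if and only if $\pi_!E\in\D^b(X)$. The right adjoint of $\pi_!$ is pullback to $\tilde X$ followed by pushforward to $[\tilde X/T]$. It is t-exact and conservative as well.

Every pair $(B,\Delta)$ arises from the Delaunay variety $B\times X(\Delta,T,1)$. By \eqref{EqDuality} the categories $\D(\cZ_i)$ are dualizable, so $\C=\D(B)\otimes\D(\cZ_0)\otimes\dots\otimes\D(\cZ_r)$. We can therefore form external products of equivalences. By Lemma \ref{LemGenerators}, such a product preserves $\C^b$ if each factor preserves the corresponding subcategory.

\begin{lem}\label{LemHeart}
An equivalence $\C\to\C'$ which maps the sheaves in $\C^b$ onto the sheaves in $\C'^b$ is t-exact. A t-exact equivalence is determined by its restriction to the hearts. The automorphisms of the identity functor of $\C$ form the discrete group $\Bbbk^\times$.
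\end{lem}
\begin{proof}
The closure of each $U_v$ is proper, so every quasi-coherent sheaf is the filtered union of its subsheaves in $\C^b$. Hence the equivalence preserves the heart. It then preserves $\C^{\ge0}$ and its left orthogonal.

Apply the right adjoint of $\pi_!$ to injective quasi-coherent sheaves on $X$. The resulting sheaves receive no higher extensions from the heart, and every sheaf embeds into one of them. Thus $\C$ is the left completion of the bounded below derived category of its heart. Consequently, t-exact equivalences and their isomorphisms correspond to those of the hearts \cite[Section 1.3.3]{Lur}.

An endomorphism of the identity of the heart acts on each line bundle by a scalar. These scalars agree, as one sees on the open substack $B\times[O_\sigma/T]=B$ for a maximal cell $\sigma$. Locally, every sheaf is a quotient of a sum of such line bundles.
\end{proof}

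\subsection{Commutators and periods}\label{SubsecCommutators}
The following applies to $\C$, $\D(B)$ and $\D(\cZ)$. Suppose that auto-equivalences $n,n'$ commute up to isomorphism. The line
\[
[n,n']=\Hom(nn',n'n)
\]
depends, up to canonical isomorphism, only on their isomorphism classes. Conjugation by an equivalence $\Psi$ maps it to $[\Psi n\Psi^{-1},\Psi n'\Psi^{-1}]$. So if $\Theta$ commutes with $n$ and $n'$, then conjugation by $\Theta$ acts on $[n,n']$ by a scalar $\kappa_\Theta(n,n')$. By construction,
\begin{equation}\label{EqKappa}
\kappa_{\Psi\Theta\Psi^{-1}}(\Psi n\Psi^{-1},\Psi n'\Psi^{-1})=\kappa_\Theta(n,n').
\end{equation}
The lines and the scalars are multiplicative for external products.

An action of $H$ gives a homomorphism $c$ from $H$ to the group of auto-equivalences, together with elements $q(h,h')\in[c(h),c(h')]$. Two actions with the same $c$ differ by a class in $H^2(H,\Bbbk^\times)\cong\Hom(\Lambda^2H,\Bbbk^\times)$, and this class is the ratio of their elements $q$. So the pair $(c,q)$ determines the action up to isomorphism.

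\begin{definition}
The \textbf{period} of $X$ is the pair $(c,q)$ which belongs to the action of $H$ on $\D(B)=\D([G/T])$ by characters of $T$ and by translations by $u(Y)$.
\end{definition}

\noindent Thus $c\colon H\to N^0$ is the product of the homomorphisms $M\to\hat B$ and $Y\to B$. Up to a simultaneous inversion, which plays no role below, we have
\begin{equation}\label{EqPeriod}
[(\xi,b),(\xi',b')]=\cP_{\xi,b'}^{-1}\otimes\cP_{\xi',b},\qquad q\big((m,y),(m',y')\big)=\tau(m,y')\otimes\tau(m',y)^{-1}.
\end{equation}
If $B=0$, we write $u(m,y)=m(u(y))$. The period is then the alternating bicharacter
\[
q_u\big((m,y),(m',y')\big)=u(m,y')/u(m',y).
\]
The $T$-torsor $\tilde X\to B\times\cZ$ is the product of the torsors $G\to B$ and $Z\to\cZ$. Hence \textit{the action of $X$ is the external product of the action $(c,q)$ and the canonical action}.

The lines in \eqref{EqPeriod} form a line bundle on $N^0\times N^0$ which is trivialized at the origin. Let $\Psi_B$ be an equivalence with isometric isomorphism $\gamma$. Conjugation by $\Psi_B$ gives an isomorphism $\gamma_*$ of these line bundles over $\gamma\times\gamma$. It respects the trivializations and therefore depends only on $\gamma$.

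\subsection{Lifting equivalences}

\begin{definition}
An equivalence $\Psi\colon\C\to\C'$ is \textbf{admissible} if $\Psi(\C^b)=\C'^b$ and $\Psi N\Psi^{-1}=N'$. Since $N^0$ is the maximal divisible subgroup of $N$, conjugation by $\Psi$ then induces an isomorphism
\[
f_\Psi\colon H=N/N^0\longrightarrow N'/N'^0=H'.
\]
\end{definition}

\noindent Let $\bG=G\times\Pic^0(X)$. By Proposition \ref{PropRouquier}, this group is an extension of $N^0$ by $\bT$.

\begin{prp}\label{PropLift}\
\begin{enumerate}
\item Every equivalence $\Phi\colon\D(X)\to\D(X')$ has an admissible lift $\tilde\Phi\colon\C\to\C'$ with $\pi'_!\tilde\Phi\cong\Phi\pi_!$ which intertwines the actions of $X$ and $X'$ along $f_{\tilde\Phi}$. Lifts are compatible with composition and are unique up to the action of $X'$.
\item Every equivalence $\C\to\C'$ which intertwines these actions is a lift of an equivalence $\Phi$, and $\Phi$ is unique up to $\bT$.
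\item The lifts of the elements of $\bG$ are precisely the elements of $N$.
\end{enumerate}
\end{prp}
\begin{proof}
By Proposition \ref{PropRouquier}, $\Phi$ conjugates $\bG$ onto $\bG'$ by an isomorphism of algebraic groups. It therefore identifies the maximal tori $\bT$ and $\bT'$. This gives two actions of $\bT$ on $\D(X')$ with the same underlying homomorphism. The sheaf $\cO_{X'}$ on the diagonal has only scalar endomorphisms and no negative self-extensions. So the two actions differ by a central extension of $\bT$ by $\bG_m$. Such an extension splits, and its splittings form a torsor under $H$. Hence $\Phi$ can be made equivariant, uniquely up to $H$. By \eqref{EqDuality} this proves (2), and it proves (1) apart from admissibility.

The image in $N^0$ of an element of $\bG$ is one of its lifts. As $N^0$ and the functors $(c(h),h)$ generate $N$, this proves (3). It follows that $\tilde\Phi N\tilde\Phi^{-1}=N'$. Finally, $\tilde\Phi$ preserves $\C^b$ because $\Phi$ preserves $\D^b$.
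\end{proof}

\section{Elementary equivalences}\label{SecElementary}

\noindent We construct four types of admissible equivalences in the case $B=0$.

\subsection{Symmetries and line bundles}
An isomorphism $a\colon M\to M'$ with $a(\Delta)=\Delta'$ induces an isomorphism $Z\to Z'$ and an equivalence $a_*\colon\D(\cZ)\to\D(\cZ')$. It acts on $H$ by $(m,y)\mapsto(am,ay)$.

Let $\mathrm E(\Delta)$ be the group of $\lambda\in\End(M)$ for which every edge vector is an eigenvector. Such a $\lambda$ preserves the direction space of each cell. So $x^{\lambda(v-w)}$ is a unit on $U_v\cap U_w$. These units are the transition functions of a line bundle $\cL_\lambda$ on $\cZ$ with fibre $\chi^{\lambda(v)}$ at $p_v$. The tensor product with $\cL_\lambda$ acts on $H$ by $(m,y)\mapsto(m+\lambda y,y)$.

Both types intertwine the canonical actions, because all isomorphisms involved send monomials to monomials with coefficient $1$.

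\subsection{Spherical twists in a nodal factor}\label{SubsecTwists}
Let $X=C_1$ and let $x\in C_1$ be smooth. The action of $C_1$ is the canonical one. So every lift of an auto-equivalence of $\D(C_1)$ is admissible and intertwines the canonical action with itself.

The spherical twist $T_{\Bbbk(x)}$ is the tensor product with $\cO(x)$ \cite{ST}. It acts on $\bT=T\times\hat T$ by an elementary matrix which fixes $\hat T$. The objects $\Bbbk(x)$ and $\cO$ lie in one orbit \cite{BK,Opp}, so $T_\cO$ is conjugate to $T_{\Bbbk(x)}$. Moreover, $T_\cO$ commutes with $T$ because $\cO$ is $T$-invariant. Hence it acts by an elementary matrix which fixes $T$. Together, the two twists realize all of $\SL_2(\Z)$.

For general $\Delta$, we apply their lifts to a single factor $\D(\cZ_i)$ with $i\ge1$.

\begin{definition}\label{DefGamma}
For $i\ge1$, orient $H_i$ by the basis $(e_i,0),(0,e_i)$. Let $\Gamma(\Delta,\Delta')$ be the set of isomorphisms $f\colon H\to H'$ with the following two properties.
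\begin{enumerate}
\item On $H_0$ we have $f(m,y)=(a(m+\lambda y),ay)$, where $\lambda\in\mathrm E(\Delta_0)$ and $a\colon M_0\to M_0'$ is an isomorphism with $a(\Delta_0)=\Delta_0'$.
\item For each $i\ge1$, the map $f$ sends $H_i$ onto some $H'_j$ with $j\ge1$ and preserves the orientations.
\end{enumerate}
\end{definition}

\noindent The group $\Gamma(\Delta,\Delta)$ is the group $\Gamma(\Delta)$ of the introduction. By composing the equivalences above, we can choose for each $f\in\Gamma(\Delta,\Delta')$ an admissible equivalence
\[
\Psi_f\colon\D(\cZ)\longrightarrow\D(\cZ')
\]
which intertwines the canonical actions along $f$. We take $\Psi_{\Id}=\Id$.

\subsection{Rescalings}
A $T$-equivariant automorphism $\rho$ of $Z$ which preserves all orbits acts on each irreducible component $Z_\sigma$ by an element $t_\sigma\in T$.

\begin{definition}
We call $\rho$ a \textbf{rescaling} if there is a homomorphism $\beta\colon Y\to T$ with $t_{\sigma+y}=\beta(y)t_\sigma$ for all $\sigma$ and $y$. We denote by $K_\Delta\subseteq\Hom(\Lambda^2H,\Bbbk^\times)$ the group of all $q_\beta$ which arise from rescalings.
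\end{definition}

\noindent The condition says that $\rho s_y\rho^{-1}=\beta(y)s_y$. So $\rho$ transforms the canonical action into the action with $u=\beta$. In other words, $\rho$ commutes with all elements of $H$ and
\begin{equation}\label{EqRescaling}
\kappa_\rho=q_\beta.
\end{equation}

\begin{lem}\label{LemRescalings}\
\begin{enumerate}
\item Every element of $K_\Delta$ is trivial on $M\times M$, on $Y\times Y$ and on $H_i\times H_j$ for $i\ne j$.
\item For each $0\le i\le r$ there is an integral alternating form $\omega_i$ on $H$ with radical $\bigoplus_{j\ne i}H_j$ such that $2^{\omega_i}\in K_\Delta$.
\item The rescalings with $\beta=1$ form a group which contains $T$ with finite index. It equals $T$ if $\rk M\le4$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $M_\R$ is simply connected, a rescaling determines a function $\phi\colon M\to\Bbbk^\times$ with $\phi(0)=1$ and $\phi(v)/\phi(w)=(v-w)(t_\sigma)$ for all vertices $v,w$ of $\sigma$. It satisfies
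\begin{equation}\label{EqPhi}
\phi(v+y)=\phi(v)\,\phi(y)\,\beta(v,y).
\end{equation}
Let $a\in M_i$ and $b\in M_j$ be edge vectors with $i\ne j$. Then $0,a,b,a+b$ span a cell, so $\phi(a+b)=\phi(a)\phi(b)$ and $\beta(a,b)=1$. This proves (1).

Let $v_i$ be the component of $v$ in $M_i$. On the vertices of a maximal cell $\sigma$, the function $d\langle v_i,v_i\rangle$ agrees with an affine function. For sufficiently divisible $d$, its linear part is a cocharacter $\zeta_\sigma$ of $T$. The elements $t_\sigma=\zeta_\sigma(2)$ define a rescaling with $\beta(m,y)=2^{2d\langle m_i,y_i\rangle}$. This proves (2).

If $\beta=1$, then $\phi$ is a character by \eqref{EqPhi}. Modulo $T$, each $t_\sigma$ is then trivial on the lattice generated by the differences of the vertices of $\sigma$. This lattice has finite index in $M$. By a theorem of Voronoi it equals $M$ if $\rk M\le4$, see \cite[Section 1]{AN}.
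\end{proof}

\section{The classification of admissible equivalences}\label{SecClassification}

\noindent We show that every admissible equivalence is built from those of Section \ref{SecElementary} and an equivalence of the abelian parts.

\subsection{Weights of morphism spaces}
For $E,F\in\C^b$, let $\Omega(E,F)\subseteq H$ be the image of the set
\[
\{n\in N\mid\Hom^\bullet(E,nF)\ne0\}.
\]
If $\Psi$ is admissible, then $\Omega(\Psi E,\Psi F)=f_\Psi(\Omega(E,F))$. The first lemma recovers $M_0$ from these sets.

\begin{lem}\label{LemWeights}
A linear form $\ell\colon H\to\R$ is bounded on each set $\Omega(E,F)$ if and only if $\ell(M_0)=0$. Consequently, $f_\Psi(M_0)=M_0'$ for every admissible $\Psi$.
\end{lem}
\begin{proof}
Suppose that $\ell(M_0)=0$. We may assume that $E$ and $F$ are among the generators in Lemma \ref{LemGenerators}. The projection of $\Omega(E,F)$ to $Y$ is finite because the supports are quasi-compact. The generators are external products. By the K\"unneth formula it remains to bound the weights of $\Ext^\bullet$ between structure sheaves of nodes and components of the infinite chain of lines. The sheaf $\mathcal Hom$ is coherent with proper support. The higher sheaves $\mathcal Ext^j$ have finite length. They are $2$-periodic together with their weights, because the local equation $x^ex^{-e}$ of a node has weight zero. So only finitely many weights occur.

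Conversely, let $a,b$ be edge vectors which are not cellmates. The monomials on the rays through $a$ and $b$ span a subring $S\cong\Bbbk[x^a,x^b]/(x^ax^b)$ of $R$. The other monomials span an ideal. Thus $S$ is a graded retract of $R$, and $\Ext^\bullet_S(\Bbbk,\Bbbk)$ is a graded summand of $\Ext^\bullet_R(\Bbbk,\Bbbk)$. The periodic resolution over $S$ shows that the weight $-j(a+b)$ occurs in degree $2j$ for every $j\ge0$. If $\ell$ is bounded on $\Omega(E,E)$ for $E=\Bbbk(0)\boxtimes\Bbbk(p_0)$, it follows that $\ell(a+b)=0$. Lemma \ref{LemNodal} gives $\ell(M_0)=0$.

The last assertion follows since $M_0$ is a direct summand of $H$.
\end{proof}

\noindent The second lemma is a leading term argument.

\begin{lem}\label{LemVertex}
Let $0\ne E\in\C^b$. Then $\Omega(E,E)\subseteq M$ if and only if $V(E)$ is a single vertex.
\end{lem}
\begin{proof}
If $V(E)$ is a single vertex, then $E$ and its translates by $y\ne0$ have disjoint supports.

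Otherwise, let $v\ne w$ be the points at which a generic linear form attains its maximum and its minimum on $V(E)$. Put $y=v-w$. The images in $Z$ of the supports of $E$ and $s_{y*}E$ meet exactly in $p_v$. Choose $b\in B$ such that the supports of $E$ and $E'=(t_b\times s_y)_*E$ meet. Then $\mathcal Hom(E,E')$ is nonzero. It is bounded below, and its cohomology sheaves are coherent and supported on $B\times\{p_v\}$. Its pushforward to $B$ therefore has a nonzero weight component $K$, which is again bounded below with coherent cohomology.

The Mukai transform of $K$ is a nonzero complex with coherent cohomology on the smooth variety $\hat B$. Its fibre at a point $\xi$ is an iterated cone of multiplications by local parameters. By Nakayama's lemma, this fibre is nonzero whenever $\xi$ lies in the support of a cohomology sheaf. So $H^\bullet(B,K\otimes\cP_\xi)\ne0$ for some $\xi$. This space is $\Hom^\bullet(E,nE)$ for an element $n=(\xi,b,m,y)$. Hence $\Omega(E,E)\not\subseteq M$.
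\end{proof}

\subsection{Equivalences which preserve the characters}

\begin{prp}\label{PropStandard}
Let $\Psi\colon\C\to\C'$ be admissible with $f_\Psi(M)=M'$. Then
\[
\Psi\cong\Psi_B\boxtimes\big(a_*\circ h\circ\rho\circ(\cL_\lambda\otimes-)\big)
\]
for an equivalence $\Psi_B\colon\D(B)\to\D(B')$, an isomorphism $a\colon M\to M'$ with $a(\Delta)=\Delta'$, elements $h\in H$ and $\lambda\in\mathrm E(\Delta)$, and a rescaling $\rho$. In particular, $f_\Psi\in\Gamma(\Delta,\Delta')$. If $f_\Psi=\Id$, then $a=\Id$ and $\lambda=0$.
\end{prp}
\begin{proof}
\textit{Step 1: vertices.} Let $\mathcal S_v\subseteq\C^b$ consist of the objects with $V(E)\subseteq\{v\}$. By Lemma \ref{LemVertex}, $\Psi$ maps a nonzero object of $\mathcal S_v$ into some $\mathcal S'_{v'}$. Taking direct sums shows that $v'$ depends only on $v$. The same holds for $\Psi^{-1}$. So there is a bijection $v\mapsto v'$ with $\Psi(\mathcal S_v)=\mathcal S'_{v'}$. A vertex $v$ lies in $V(E)$ if and only if $\Hom^\bullet(E,F)\ne0$ for some $F\in\mathcal S_v$. Hence the bijection maps $V(E)$ onto $V(\Psi E)$ for all $E\in\C^b$.\smallskip

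\textit{Step 2: the abelian part.} For a finite set $I$ of vertices, let $\mathcal K_I$ be the thick subcategory generated by all $E$ with $I\not\subseteq V(E)$. If $I$ lies in no cell, then $\mathcal K_I=\C^b$ by Lemma \ref{LemGenerators}. If $I$ lies in a cell $\sigma$, then all objects of $\mathcal K_I$ vanish over $O_\sigma$. So the bijection of Step 1 maps the vertex set $I$ of a maximal cell $\sigma$ to the vertex set $I'$ of a maximal cell, and $\Psi(\mathcal K_I)=\mathcal K'_{I'}$.

By Lemma \ref{LemGenerators} again, this $\mathcal K_I$ is the kernel of the restriction to the open substack $B\times[O_\sigma/T]=B$. Hence $\C^b/\mathcal K_I\simeq\D^b(B)$ by \cite[Theorem 3.2]{Miy}, and $\Psi$ induces an equivalence $\Psi_B\colon\D^b(B)\to\D^b(B')$. By Orlov's theorem, $\Psi_B\boxtimes\Id$ is admissible. After composing with its inverse, we may assume that $B'=B$ and $\Psi_B=\Id$.

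The group $N^0\times M$ preserves $\mathcal K_I$ and acts on the quotient through $N^0$. It follows that $\Psi$ centralizes $N^0$ and conjugates $\chi^m$ to $\chi^{am}$, where $a=f_\Psi|_M$. The actions of $M$ and $M'$ on the quotient are trivial, including their commutation isomorphisms. So conjugation by $\Psi$ matches these isomorphisms. By Section \ref{SubsecCommutators}, $\Psi$ intertwines the actions of $M$ and $M'$.\smallskip

\textit{Step 3: exactness.} The simple sheaves in $\C^b$ are the sheaves $S=\Bbbk(b)\boxtimes(\chi^m\otimes\Bbbk(p_v))$. They form a single $N$-orbit. The object $E=\Psi(S)$ is supported over one vertex and is invariant under $\hat B$. A coherent sheaf on $B$ which is invariant under $\hat B$ has finite support, as one sees by taking determinants on a curve in its support. Since $E$ is indecomposable, it is supported at a single point.

If $E$ had cohomology in two degrees, then a nonzero map from the top cohomology to a twist of the bottom cohomology would give a morphism $E\to\chi^m\otimes E$ of negative degree. There is no such morphism for $S$. So $E=F[j]$ for a sheaf $F$ of finite length. Moreover, $\bigoplus_m\Hom(F,\chi^m\otimes F)=\Bbbk$, which forces $F$ to be simple.

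As $\Psi$ normalizes $N$, the functor $\Psi[-j]$ maps the simple sheaves bijectively onto the simple sheaves. An object of $\C^b$ lies in degrees $\le0$ if and only if it has no morphism of negative degree to a simple sheaf. Hence $\Psi[-j]$ is t-exact on $\C^b$, and $j=0$ because $\Psi_B=\Id$. By Lemma \ref{LemHeart}, $\Psi$ is t-exact and it suffices to identify it on the hearts.\smallskip

\textit{Step 4: reconstruction.} Pass to $M$-equivariant objects in the hearts. This gives an equivalence
\[
\QCoh(B\times Z)\longrightarrow\QCoh(B\times Z')
\]
which is equivariant for the isomorphism $T\cong T'$ defined by $a$. We recover $\Psi$ from it on $T$-equivariant objects. By the Gabriel--Rosenberg theorem \cite{Bra}, every equivalence between the categories of quasi-coherent sheaves on quasi-separated schemes has the form $\alpha_*(\cL\otimes-)$ for an isomorphism $\alpha$ and a line bundle $\cL$. In our case, the equivariant structure shows that $\alpha$ is equivariant and provides a linearization of $\cL$.

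The scheme $Z$ is a connected union of rational varieties, so it has no nonconstant map to $B$ or to $\Pic(B)$. Also, $B$ has no nonconstant map to a torus. Since $\Psi_B=\Id$, it follows that $\alpha$ is the product of $\Id_B$ with an isomorphism $Z\to Z'$ and that $\cL$ is pulled back from $\cZ$. We may now assume that $B=0$.\smallskip

\textit{Step 5: the toric part.} The isomorphism $\alpha$ permutes the orbits. The weights of the coordinates on the invariant lines through a fixed point are the edge vectors. Hence the map on vertices is affine with linear part $a$, and $a(\Delta)=\Delta'$. After removing $a_*$ and some $s_{y*}$, we are left with an equivariant automorphism $\rho$ which preserves all orbits.

Let $\mu_v\in M$ be the weight of $\cL$ at $p_v$. Apply $\Psi s_{y*}\Psi^{-1}\in H$ to the simple sheaves. This shows that $\mu_{v+y}-\mu_v$ does not depend on $v$. Thus $\mu_v=\mu_0+\lambda(v)$ with $\lambda\in\End(M)$. Restriction to the invariant lines gives $\lambda\in\mathrm E(\Delta)$. The line bundle $\cL\otimes\cL_\lambda^{-1}\otimes\chi^{-\mu_0}$ has an invariant generator on each $U_v$, so its transition functions are constant. The cover $(U_v)$ has the same nerve as the cover of $M_\R$ by open stars, and this nerve is contractible. Therefore $\cL\cong\chi^{\mu_0}\otimes\cL_\lambda$.

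It follows that $\rho s_y\rho^{-1}s_y^{-1}$ induces a functor isomorphic to the identity. On a chart $U_v$, this automorphism multiplies each monomial $x^m$ by a scalar $\epsilon_m$. The isomorphism of functors acts on each $\chi^m$ by a scalar $\eta_m$. Naturality with respect to multiplication by $x^m$ gives $\epsilon_m^{\pm1}=\eta_{m+m'}/\eta_{m'}$ for all $m'$, with a fixed sign. So $\epsilon$ is a character of $M$ which does not depend on $v$. This says that $\rho$ is a rescaling.
\end{proof}

\subsection{The general case}
Proposition \ref{PropStandard} applies to every conjugate of a rescaling. We use this to control an arbitrary admissible equivalence.

\begin{prp}\label{PropBlocks}
If $\Psi\colon\C\to\C'$ is admissible, then $f=f_\Psi$ maps $H_0$ onto $H_0'$ and each $H_i$ with $i\ge1$ onto some $H_j'$ with $j\ge1$.
\end{prp}
\begin{proof}
Let $\rho_i$ be a rescaling with $\kappa_{\rho_i}=2^{\omega_i}$, as in Lemma \ref{LemRescalings}(2). Put $\omega_i'=f_*\omega_i$. The equivalence
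\[
\Theta=\Psi\circ(\Id\boxtimes\rho_i)\circ\Psi^{-1}
\]
is admissible and centralizes $N'$. By \eqref{EqKappa}, the restriction of $\kappa_\Theta$ to $H'$ is $2^{\omega_i'}$. On the other hand, Proposition \ref{PropStandard} gives $\Theta\cong\Theta_B\boxtimes(h\circ\rho)$ with $h\in H'$ and a rescaling $\rho$. The factors $\Theta_B$ and $h$ do not contribute to this restriction. So $2^{\omega_i'}\in K_{\Delta'}$ by \eqref{EqRescaling}. By Lemma \ref{LemRescalings}(1), the blocks $H'_j$ are mutually orthogonal for $\omega_i'$, and $Y'$ is isotropic.

Let $i\ge1$. The form $\omega_i'$ has rank two, so it is nonzero on exactly one block $H'_{j(i)}$. Its radical contains $f(M_0)$, which is $M_0'$ by Lemma \ref{LemWeights}. As $Y_0'$ is isotropic, the form vanishes on $H_0'$. Hence $j(i)\ge1$ and the radical of $\omega_i'$ is $\bigoplus_{j\ne j(i)}H'_j$. These radicals are pairwise distinct, so $i\mapsto j(i)$ is injective. The same argument for $\Psi^{-1}$ gives $r=r'$. Intersecting the radicals yields $f(H_0)=H_0'$.

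The form $\omega_0'$ is now non-degenerate on $H_0'$ and has rank $\rk H_0'$. So it vanishes on the other blocks, and its radical is $\bigoplus_{j\ge1}H'_j$. Finally, $H_i$ is the intersection of the radicals of all $\omega_l$ with $l\ne i$. Therefore $f(H_i)=H'_{j(i)}$.
\end{proof}

\begin{thm}\label{ThmStructure}
If $\Psi\colon\C\to\C'$ is admissible, then $f=f_\Psi$ lies in $\Gamma(\Delta,\Delta')$ and
\[
\Psi\cong\Psi_B\boxtimes(\Psi_f\circ h\circ\rho)
\]
for an equivalence $\Psi_B\colon\D(B)\to\D(B')$, an element $h\in H$ and a rescaling $\rho$.
\end{thm}
\begin{proof}
By Proposition \ref{PropBlocks}, each $f(e_i,0)$ is a primitive vector in a block $H'_{j(i)}\cong\Z^2$. Choose $g\in\SL_2(\Z)^r\subseteq\Gamma(\Delta')$ which maps it to $(e'_{j(i)},0)$ for all $i$. Since $f(M_0)=M_0'$, we get $gf(M)=M'$. Proposition \ref{PropStandard} applied to $(\Id\boxtimes\Psi_g)\circ\Psi$ shows that $gf$, and hence $f$, lies in $\Gamma(\Delta,\Delta')$. Now apply the same proposition to $(\Id\boxtimes\Psi_f)^{-1}\circ\Psi$.
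\end{proof}

\section{The proofs of Theorem \ref{A} and Theorem \ref{B}}\label{SecProofs}

\noindent It remains to decide which equivalences in Theorem \ref{ThmStructure} descend to the varieties. Let $X$ and $X'$ have periods $(c,q)$ and $(c',q')$.

\begin{definition}\label{DefRespect}
Let $f\in\Gamma(\Delta,\Delta')$ and let $\gamma\colon\hat B\times B\to\hat B'\times B'$ be isometric. The pair $(f,\gamma)$ \textbf{respects the periods} if
\[
\gamma\circ c=c'\circ f\qquad\text{and}\qquad f^*q'/\gamma_*q\in K_\Delta.
\]
We denote the set of these pairs by $U(X,X')$ and put $U(X)=U(X,X)$.
\end{definition}

\noindent The first condition ensures that $f^*q'$ and $\gamma_*q$ take values in the same lines, so their ratio is an alternating bicharacter of $H$.

Given an equivalence $\Phi\colon\D^b(X)\to\D^b(X')$, write a lift of $\Phi$ as in Theorem \ref{ThmStructure}. Let $\gamma$ be the isometric isomorphism of $\Psi_B$ and put $\Upsilon(\Phi)=(f,\gamma)$. This pair describes conjugation by the lift on $N$. It is therefore independent of the lift and compatible with composition.

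\begin{thm}\label{ThmTorelli}
The map $\Upsilon$ sends the set of equivalences $\D^b(X)\to\D^b(X')$ onto $U(X,X')$. In particular, $X$ and $X'$ are derived equivalent if and only if $U(X,X')\ne\emptyset$.
\end{thm}
\begin{proof}
Let $\Psi=\Psi_B\boxtimes(\Psi_f\circ h\circ\rho)$ and let $\kappa_\rho=q_\beta$. Conjugation by $\Psi_B$ turns the action $(c,q)$ into $(\gamma c,\gamma_*q)$. The second factor turns the canonical action into its twist by $q_\beta$, transported along $f$. By Section \ref{SubsecCommutators}, $\Psi$ intertwines the actions of $X$ and $X'$ if and only if
\begin{equation}\label{EqDescent}
\gamma c=c'f\qquad\text{and}\qquad f^*q'=q_\beta\cdot\gamma_*q.
\end{equation}
So $\Upsilon(\Phi)\in U(X,X')$ by Proposition \ref{PropLift}(1).

Conversely, let $(f,\gamma)\in U(X,X')$. Orlov's theorem provides $\Psi_B$, and the definition of $K_\Delta$ provides a rescaling such that \eqref{EqDescent} holds. The resulting equivalence descends by Proposition \ref{PropLift}(2).
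\end{proof}

\noindent A rescaling with $\beta=1$ defines an automorphism of $\tilde X$ which commutes with $G$ and $Y$. Let $G^+\subseteq\Aut(X)$ be generated by $G$ and these rescalings. It is commutative and acts trivially on $\Pic^0(X)$. By Lemma \ref{LemRescalings}(3), it contains $G$ with finite index and equals $G$ if $\rk M\le4$.

\begin{thm}\label{ThmAut}
There is a short exact sequence of groups
\[
\mathbf 1\longrightarrow\Z\times G^+\times\Pic^0(X)\longrightarrow\Aut(\D^b(X))\overset{\Upsilon}{\longrightarrow}U(X)\longrightarrow\mathbf 1.
\]
\end{thm}
\begin{proof}
Surjectivity is part of Theorem \ref{ThmTorelli}. The group on the left embeds into $\Aut(\D^b(X))$ as a group of standard equivalences. Its lifts centralize $N$, so it lies in the kernel of $\Upsilon$.

Suppose that $\Upsilon(\Phi)$ is trivial. By Theorem \ref{ThmStructure} and Orlov's theorem, a lift of $\Phi$ is the composition of a shift, an element of $N$ and a rescaling. By \eqref{EqDescent}, the rescaling has $\beta=1$. After changing $\Phi$ by an element of $\Z\times G^+$, the lift therefore lies in $N$. Parts (2) and (3) of Proposition \ref{PropLift} now give $\Phi\in G\times\Pic^0(X)$.
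\end{proof}

\begin{exa}
Let $\rk M=1$. This is the case for a general point of the boundary. Then $\Gamma(\Delta)=\SL_2(\Z)$ and $K_\Delta=\Hom(\Lambda^2H,\Bbbk^\times)$, so
\[
U(X)=\{(f,\gamma)\in\SL_2(\Z)\times U(B)\mid\gamma c=cf\}.
\]
For $X=C_1$ we obtain an extension of $\SL_2(\Z)$ by $\Z\times(\Bbbk^\times)^2$, in which $-1$ is induced by an involution of the curve. This agrees with \cite{BK} and \cite{Opp}.
\end{exa}

\begin{exa}
Let $B=0$, let $\Delta$ be cubical of rank $g\ge3$ and let $u$ be symmetric. Modulo $K_\Delta$, the period is $\prod_{i<j}u(e_i,e_j)^{\omega_{ij}}$, where $\omega_{ij}$ pairs $H_i$ with $H_j$ by the determinant. For $u=1$ we have $X=C_1^g$ and $U(X)=\SL_2(\Z)\wr\mathfrak S_g$. If the numbers $u(e_i,e_j)$ with $i<j$ are multiplicatively independent, then $U(X)$ must fix each $\omega_{ij}$. It is then the diagonal copy of $\SL_2(\Z)$.
\end{exa}

\section{Transitivity and rigidity}\label{SecTransitivity}

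\noindent We determine when Mukai's duality survives in the limit and then prove Theorem \ref{DD}.

\begin{thm}\label{ThmTransitivity}
Let $X$ be a stable limit and let $x\in X$ be a smooth point. The following are equivalent.
\begin{enumerate}
\item Some auto-equivalence maps $\Bbbk(x)$ to a line bundle.
\item Some auto-equivalence maps $\Bbbk(x)$ to a vector bundle.
\item The decomposition $\Delta$ is cubical.
\end{enumerate}
\end{thm}
\begin{proof}
Clearly (1) implies (2). Assume (2). The subtorus $\hat T_0=\Hom(Y_0,\bG_m)$ of $\bT$ is the annihilator of $M_0\oplus H_1\oplus\dots\oplus H_r$. This sublattice is invariant under $\Gamma(\Delta)$, so every auto-equivalence normalizes $\hat T_0$. As $\hat T_0\subseteq\Pic^0(X)$ fixes $\Bbbk(x)$, it also fixes the vector bundle. Taking determinants shows that $\hat T_0$ has finite exponent. Hence $M_0=0$.

Assume (3). On $C_1$, the functor $\mathsf F=T_{\Bbbk(z)}T_\cO T_{\Bbbk(z)}$ maps the skyscraper sheaf of the smooth point $z$ to $\cO[1]$. It thus conjugates $\hat T$ to $T$. Being a product of the elementary matrices from Section \ref{SubsecTwists}, its matrix is a rotation $J$ of order four. Let $f$ act by $J$ on every block, and let $\Psi_f$ be the external product of lifts of $\mathsf F$.

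The data of $X$ are symmetric. So we may identify $\hat B\times B$ with $B\otimes\Z^2$ in such a way that $c\colon M\otimes\Z^2\to B\otimes\Z^2$ is induced by a single map $M\to B$. Let $\gamma$ act by $J$. It is isometric and is realized by a Mukai transform $\Psi_B$. We have $\gamma c=cf$. In \eqref{EqPeriod}, both $\cP$ and $\tau$ are bimultiplicative and symmetric. Replacing $(m,y)$ by $(y,-m)$ in both arguments therefore interchanges the two factors, and $f^*q=\gamma_*q$. So $\Psi=\Psi_B\boxtimes\Psi_f$ descends to an auto-equivalence $\Phi$.

We claim that the perfect complex $F=\Phi(\Bbbk(x))$ is a shifted line bundle. Let $S\in\C^b$ be a simple sheaf, so that $\pi_!S=\Bbbk(p)$ for a $T$-fixed point $p\in X$. Then
\[
\Hom^\bullet(F,\Bbbk(p))\cong\Hom^\bullet(\Bbbk(x),\pi_!\Psi^{-1}S).
\]
The object $\Psi^{-1}S$ is the external product of a shifted line bundle on $B$ with objects $E_i$ on the stacks $\cZ_i$. The dimension of the right hand side is the product of the numbers $d_i$, where $d_i$ is the total dimension of the fibres of $E_i$ at all open orbits. The same formula for $C_1$ gives $d_i=\dim\Hom^\bullet(\cO,\Bbbk(p))=1$. Hence $F$ is a shifted line bundle near every $T$-fixed point.

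Finally, $F$ is invariant under $T$ because $\Bbbk(x)$ is invariant under $\hat T$. Every $T$-orbit has a fixed point in its closure and $X$ is connected. This proves the claim, and (1) follows.
\end{proof}

\begin{exa}\label{ExJacobian}
Let $X$ be the canonical compactified Jacobian of a stable curve. Then $M$ is the first homology of the dual graph, with the form for which the edges are orthonormal \cite{Ale04}. The edge vectors are the oriented circuits \cite{BHN}. If two circuits share an edge, the graph contains a theta subgraph and hence two different circuits which are not orthogonal. So $\Delta$ is cubical if and only if no two circuits share an edge.
\end{exa}

\begin{thm}\label{ThmRigid}
Suppose that $r=0$ and that $c(M)$ is Zariski dense in $\hat B$. Then every equivalence $\Phi\colon\D^b(X)\to\D^b(X')$ with a Delaunay variety $X'$ is standard. In particular,
\[
\Aut(\D^b(X))\cong\Z\times\big(\Pic(X)\rtimes\Aut(X)\big).
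\]
\end{thm}
\begin{proof}
Let $\Upsilon(\Phi)=(f,\gamma)$. As $M=M_0$, we have $f(M)=M'$. Hence $\gamma(c(M))=c'(M')\subseteq\hat B'$, and density gives $\gamma(\hat B)=\hat B'$. An isometric isomorphism with this property is induced by an isomorphism $B\to B'$ and a line bundle. So $\Psi_B$ is standard by Orlov's theorem. By Proposition \ref{PropStandard}, a lift of $\Phi$ is t-exact up to shift. The same then holds for $\Phi$, and the Gabriel--Rosenberg theorem shows that $\Phi$ is standard.
\end{proof}

\noindent The simplest example is the union of two projective planes from the introduction. It is the canonical compactified Jacobian of two smooth rational curves which meet in three points.

\begin{rem}\label{RemLimits}
For polarizations of higher degree, $Y$ need not act transitively on the vertices. Transitivity is essential in Lemma \ref{LemVertex}, where it moves the lowest vertex of a support onto the highest one. It also ensures that $\Aut^0(X)=G$. Without it, the analogue of Theorem \ref{ThmAut} is false: by \cite{Opp}, the group $\Aut(\D^b(C_n))$ for $n\ge2$ surjects onto the mapping class group of the $n$-punctured torus, and not only onto $\SL_2(\Z)$. We do not determine the corresponding groups in higher dimension.
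\end{rem}

\appendix
\section{The identity component of the group of auto-equivalences}

\noindent The second part of the following proposition is due to Rouquier \cite{Rou} for smooth projective varieties, and we adapt his argument. For $\Pic^0$ of stable limits see also \cite{Kas}.

\begin{prp}\label{PropRouquier}
Let $X$ and $X'$ be Delaunay varieties.
\begin{enumerate}
\item We have $\Aut^0(X)=G$, and $\Pic^0(X)$ is an extension of $\hat B$ by $\hat T$. The two groups commute in $\Aut(\D^b(X))$.
\item Conjugation by an equivalence $\Phi\colon\D^b(X)\to\D^b(X')$ defines an isomorphism of algebraic groups $G\times\Pic^0(X)\to G'\times\Pic^0(X')$.
\end{enumerate}
\end{prp}
\begin{proof}
(1) The group $G$ acts faithfully on $X$. A vector field on $X$ lifts to $\tilde X$, where it is tangent to all components and to their intersections. On a component $G\times^TZ_\sigma$ it is thus logarithmic along the boundary, and hence given by an element $\zeta_\sigma\in\Lie G$. All $\zeta_\sigma$ have the same image in $\Lie B$. After subtracting an element of $\Lie G$, we may assume that $\zeta_\sigma\in\Lie T=\Hom(M,\Bbbk)$. As in Lemma \ref{LemRescalings}, there is a function $\phi\colon M\to\Bbbk$ with $\phi(v)-\phi(w)=\zeta_\sigma(v-w)$ for $v,w\in\sigma$. Since $\zeta_{\sigma+y}=\zeta_\sigma$, the function $\phi$ is affine. So all $\zeta_\sigma$ coincide, and $\Aut^0(X)=G$.

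The $Y$-linearized line bundles of degree zero on $B$ form an extension of $\hat B$ by $\hat T$. It embeds into $\Pic^0(X)$ by pullback and descent. To see that this is all of $\Pic^0(X)$, use the cellular resolution of $\cO_Z$ by the sheaves $\cO_{Z_\sigma}$. Since $H^\bullet(Z_\sigma,\cO)=\Bbbk$ and $M_\R$ is contractible, it gives $H^\bullet(\tilde X,\cO)=H^\bullet(B,\cO)$. The spectral sequence of the covering $\tilde X\to X$ then gives $h^1(X,\cO)\le\rk Y+\dim B$, as required. Finally, the connected group $G$ acts trivially on the semiabelian variety $\Pic^0(X)$.

(2) The functors $\Phi g\Phi^{-1}$ with $g\in\bG$ form a family with a kernel $\mathcal M\in\D^b(\bG\times X'\times X')$. It is bounded because the kernels of $\Phi$ and $\Phi^{-1}$ are relatively perfect. Its restriction to $\{1\}\times\{x\}\times X'$ is $\Bbbk(x)$ for all $x$. By the local criterion for flatness and properness of $X'$, there is an open neighbourhood $V$ of $1$ over which $\mathcal M$ is a sheaf which is finite and flat of degree one over $V\times X'$. So $\mathcal M|_V$ is a line bundle on the graph of a morphism $V\times X'\to X'$. After shrinking $V$, this is a family of automorphisms. We obtain a morphism $V\to\bG'$. Since $V$ generates $\bG$, conjugation is a homomorphism of algebraic groups $\bG\to\bG'$. Its inverse is conjugation by $\Phi^{-1}$.
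\end{proof}

\begin{thebibliography}{MRV19}

\bibitem[Ale02]{Ale02} V.~Alexeev, Complete moduli in the presence of semiabelian group action, \textit{Ann. of Math.} 155 (2002).

\bibitem[Ale04]{Ale04} V.~Alexeev, Compactified Jacobians and Torelli map, \textit{Publ. Res. Inst. Math. Sci.} 40 (2004).

\bibitem[AN99]{AN} V.~Alexeev and I.~Nakamura, On Mumford's construction of degenerating abelian varieties, \textit{Tohoku Math. J.} 51 (1999).

\bibitem[Ari13]{Ari} D.~Arinkin, Autoduality of compactified Jacobians for curves with plane singularities, \textit{J. Algebraic Geom.} 22 (2013).

\bibitem[Bal09]{Bal} M.~Ballard, Equivalences of derived categories of sheaves on quasi-projective schemes, arXiv:0905.3148.

\bibitem[BHN97]{BHN} R.~Bacher, P.~de la Harpe and T.~Nagnibeda, The lattice of integral flows and the lattice of integral cuts on a finite graph, \textit{Bull. Soc. Math. France} 125 (1997).

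\bibitem[BK06]{BK} I.~Burban and B.~Kreussler, Derived categories of irreducible projective curves of arithmetic genus one, \textit{Compos. Math.} 142 (2006).

\bibitem[BO01]{BO} A.~Bondal and D.~Orlov, Reconstruction of a variety from the derived category and groups of autoequivalences, \textit{Compos. Math.} 125 (2001).

\bibitem[Bra18]{Bra} M.~Brandenburg, Rosenberg's reconstruction theorem, \textit{Expo. Math.} 36 (2018).

\bibitem[CS14]{CS} A.~Canonaco and P.~Stellari, Fourier--Mukai functors in the supported case, \textit{Compos. Math.} 150 (2014).

\bibitem[Gai15]{Gai} D.~Gaitsgory, Sheaves of categories and the notion of 1-affineness, \textit{Contemp. Math.} 643 (2015).

\bibitem[Kas15]{Kas} J.~L.~Kass, Autoduality holds for a degenerating abelian variety, arXiv:1507.07963.

\bibitem[LO10]{LO} V.~Lunts and D.~Orlov, Uniqueness of enhancement for triangulated categories, \textit{J. Amer. Math. Soc.} 23 (2010).

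\bibitem[Lur17]{Lur} J.~Lurie, \textit{Higher Algebra}, 2017.

\bibitem[Miy91]{Miy} J.~Miyachi, Localization of triangulated categories and derived categories, \textit{J. Algebra} 141 (1991).

\bibitem[MRV19]{MRV} M.~Melo, A.~Rapagnetta and F.~Viviani, Fourier--Mukai and autoduality for compactified Jacobians II, \textit{Geom. Topol.} 23 (2019).

\bibitem[Muk81]{Muk} S.~Mukai, Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves, \textit{Nagoya Math. J.} 81 (1981).

\bibitem[Opp20]{Opp} S.~Opper, Spherical objects, transitivity and auto-equivalences of Kodaira cycles via gentle algebras, arXiv preprint, November 2020.

\bibitem[Orl02]{Orl} D.~Orlov, Derived categories of coherent sheaves on abelian varieties and equivalences between them, \textit{Izv. Math.} 66 (2002).

\bibitem[Plo07]{Plo} D.~Ploog, Equivariant autoequivalences for finite group actions, \textit{Adv. Math.} 216 (2007).

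\bibitem[Pol96]{Pol96} A.~Polishchuk, Symplectic biextensions and a generalization of the Fourier--Mukai transform, \textit{Math. Res. Lett.} 3 (1996).

\bibitem[Pol02]{Pol02} A.~Polishchuk, Classical Yang--Baxter equation and the $A_\infty$-constraint, \textit{Adv. Math.} 168 (2002).

\bibitem[Rou11]{Rou} R.~Rouquier, Automorphismes, graduations et cat\'egories triangul\'ees, \textit{J. Inst. Math. Jussieu} 10 (2011).

\bibitem[ST01]{ST} P.~Seidel and R.~Thomas, Braid group actions on derived categories of coherent sheaves, \textit{Duke Math. J.} 108 (2001).

\bibitem[Zuo26]{Zuo} H.~Zuo, Fourier--Mukai partners and autoequivalences of moduli spaces of vector bundles, arXiv:2609.30435.

\end{thebibliography}

\end{document}
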